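\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\Col}{\mathcal Col}
\newcommand{\eps}{\varepsilon}
\newcommand{\bI}{\mathbf I}
\newcommand{\ez}{\mathbf e_3}

\begin{document}

\title[Prescribed almost-colliding pairs]{Quasi-periodic orbits with prescribed almost-colliding pairs in the spatial $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two bodies almost collide along a collisionless orbit if their distance has lower limit zero and positive upper limit. L.~Zhao showed that, in the spatial three-body problem, quasi-periodic orbits with one almost-colliding pair have positive measure on each negative energy surface. We prove this for any number $N\ge3$ of bodies, any positive masses and any nonempty family of disjoint pairs, all of which almost collide along the same orbit. The measure remains positive when the angular momentum is also fixed, at any sufficiently large value.
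\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Almost-colliding pairs}
A bounded solution of the $N$-body problem may have unbounded velocities: two bodies can pass arbitrarily close to each other without ever meeting. From the averaged lunar problem, Marchal \cite{Marchal} predicted that such motions of three bodies in space have positive measure.

The first proof of a statement of this kind is due to Chenciner and Llibre \cite{CL}, for the planar circular restricted problem. They regularized the collision and found KAM tori crossing the collision set. F\'ejoz \cite{F02} carried this out for the planar three-body problem. Zhao \cite{Zhao} treated the spatial three-body problem and obtained a set of positive measure on each negative energy surface. Later work on the restricted problem gives asymptotically dense collision orbits \cite{GKZ} and orbits oscillating to collision \cite{Pasiut}. To our knowledge, positive measure has not been obtained for more than three bodies, or for more than one pair.

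For larger $N$, positive measure sets of quasi-periodic motions far from collisions are known when one mass dominates \cite{F04,CP}. F\'ejoz has announced an extension to arbitrary masses, using ellipses of rapidly increasing sizes (see the account in \cite{BFM}). We use the same kind of hierarchy. The centre of mass is fixed at the origin throughout.

\begin{theo}\label{main}
Let $N\ge3$, let $m_1,\dots,m_N>0$, and let $\mathcal B$ be a nonempty family of pairwise disjoint pairs in $\{1,\dots,N\}$. There is $c_0>0$ with the following property. If $E<0$ and $C\in\R^3$ satisfy $|E||C|^2>c_0$, then the level of energy $E$ and angular momentum $C$ of the spatial $N$-body problem contains a set of positive $(6N-10)$-dimensional measure whose orbits satisfy:
\begin{enumerate}
\item they are defined and collisionless for all time, and $q(t)=\mathbf q(\theta_0+t\omega)$ for a continuous map $\mathbf q$ on $\T^{3N-4}$; in particular they are bounded;
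\item $\displaystyle\liminf_{t\to\pm\infty}|q_a-q_b|=0<\limsup_{t\to\pm\infty}|q_a-q_b|$ for every $\{a,b\}\in\mathcal B$;
\item $\inf_t|q_a-q_b|>0$ for every other pair.
\end{enumerate}
Such orbits also fill a set of positive measure in every negative energy surface, and in the phase space.
\end{theo}

Up to $\lfloor N/2\rfloor$ pairs can thus almost collide. For even $N$, every body can have unbounded velocity. For $N=3$ the theorem refines \cite{Zhao} by fixing the angular momentum. The transversality argument of \cite{Zhao} uses the octupolar term, which is proportional to the difference of the two inner masses. Ours uses a short-period quadrupolar term, which is present for all masses. We do not treat overlapping pairs, small values of $|E||C|^2$, or the planar problem.

\subsection{Outline of the proof}
The general scheme of regularization, normal form, KAM theorem and transversality is that of \cite{CL,F02,Zhao}. With several pairs it meets an obstacle: simultaneous binary collisions have in general no smooth regularization \cite{MS,DD}.

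We avoid them by locking the binaries in a mean-motion resonance. Suppose that the $j$-th binary has mean motion $Q^{j-1}$, with $Q$ even, and that all binaries are at apocentre at time $0$. Then no two are ever at pericentre together. We show that the interaction of their quadrupoles makes these phases stable when the binaries are nearly rectilinear and perpendicular to the plane of the large orbits.

Resonances between two binaries were studied in astronomy by Breiter and Vokrouhlick\'y \cite{BV} and by Tremaine \cite{Tremaine}. The perpendicular rectilinear orbit is an equilibrium of the quadrupolar system studied in \cite{LZ}, and tori near it in three-body problems are considered in \cite{MPY,PSY}.

We add one binary or one body at a time, far from those already placed. The steps are as follows.
\begin{enumerate}
\item We regularize without changing time, following Knauf \cite{Knauf}, and state the induction hypothesis (Section \ref{S:reg}).
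\item We eliminate the fast angles and lock the phase of the new binary (Section \ref{S:nf}).
\item We normalize the secular system (Section \ref{S:sec}) and compute the torsion (Section \ref{S:kam}).
\item We find KAM tori crossing all the prescribed collision sets (Section \ref{S:tr}).
\end{enumerate}

\section{Hamiltonian formalism of the $N$-body problem}

\subsection{The Hamiltonian and its symmetries}
The Hamiltonian is
\[
F=\sum_a\frac{|p_a|^2}{2m_a}-\sum_{a<b}\frac{m_am_b}{|q_a-q_b|}.
\]
We write $\varpi=dp\wedge dq$ and $i_{X_F}\varpi=-dF$. Rotations and the scalings $q(t)\mapsto\rho\,q(\rho^{-3/2}t)$ preserve properties (1)--(3). They act transitively on the levels with $E<0$ and a given value of $|E||C|^2$.

Let $\ez$ be the vertical unit vector. Horizontal components of vectors are written as complex numbers. The \emph{vertical section} $Y=\{C=|C|\ez\ne0\}$ is symplectic, of dimension $2(3N-4)$. For a unit vector $c$ near $\ez$, let $R_c$ be the rotation with horizontal axis taking $\ez$ to $c$. The map $(x,c)\mapsto R_cx$, $x\in Y$, pulls $\varpi$ back to
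\begin{equation}\label{section}
\varpi|_Y-d\Bigl(|C|\,\frac{c_1dc_2-c_2dc_1}{1+c_3}\Bigr).
\end{equation}
So near $Y$ the phase space is the symplectic product of $Y$ and a disc with coordinate $\zeta=(c_1+ic_2)\sqrt{|C|/(1+c_3)}$. The action on the disc is $|\zeta|^2=|C|(1-c_3)$.

\subsection{Jacobi decomposition}
Order the pairs of $\mathcal B$, and then the remaining single bodies, as $U_1,U_2,\dots$. There are at least two of these units. Put $A_i=U_1\cup\dots\cup U_i$.

At step $i\ge2$ we write $A=A_{i-1}$ and $B=U_i$, with total masses $M_A,M_B$. Thus $A$ is a pair if $i=2$; otherwise we call it a \emph{cluster}. The letter $U$ stands for $A$ or $B$, and $U'$ for the other one. If $X$ joins the two centres of mass, the Hamiltonian of $A_i$ is
\[
F=F_A+F_B+F_{Kep}+V.
\]
Here $F_A,F_B$ are the internal Hamiltonians and $F_{Kep}$ is the Kepler Hamiltonian of $X$.

The outer ellipse will have semi-major axis close to $\eta^{-2}$, with $\eta$ small. Let $L,G$ be its Delaunay actions, $\Gamma=L-G$, $n$ its unit normal and $\lambda$ its mean longitude. Put $\ell=\eta L$. Let $\xi$ be the complex number with $|\xi|^2=\eta\Gamma$ whose argument is the longitude of the pericentre. Then
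\[
F_{Kep}=\eta^2h_K(\ell),\qquad h_K=-\mathrm{const}/\ell^2,
\]
and $\tilde X=\eta^2X$ is a smooth function of $(\ell,\lambda,\xi,n)$. The Poisson bracket of these variables is $\eta$ times a fixed bracket. Let $\ell_0$ correspond to the semi-major axis $\eta^{-2}$.

With $x_a$ the positions relative to the centre of mass of $U$, define
\[
D_U(x)=\tfrac12\sum_{a\in U}m_a\bigl(3(x_a\cdot x)^2-|x_a|^2|x|^2\bigr),\qquad D_U=D_U(\ez).
\]
Since first moments vanish, the Legendre expansion gives
\begin{equation}\label{V}
V=\eta^6(V_A+V_B)+\eta^{10}V_{AB},\qquad V_U=-M_{U'}\frac{D_U(\tilde X)}{|\tilde X|^5}+O(\eta^2).
\end{equation}
Here $\eta^6V_U$ is the value of $V$ when $U'$ is collapsed to its centre of mass. All three functions are smooth in the positions and in $\eta$.

Suppose that $B$ is a vertical pair and that $\tilde X$ describes the horizontal unit circle. Then at $\eta=0$
\begin{equation}\label{VAB}
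\frac1{2\pi}\int_0^{2\pi}V_{AB}\,d\lambda=-\frac94D_AD_B.
\end{equation}
Indeed, let $\mathcal Y_m(x)=|x|^mP_m(x_3/|x|)$, with $P_m$ the Legendre polynomial. The quartic part of the mean of $1/|\tilde X-x|$ is $\frac38\mathcal Y_4$, and $\frac12\partial_3^2\mathcal Y_4=6\mathcal Y_2$.

\section{Regularization}\label{S:reg}

\subsection{Extension through binary collisions}
We adapt the construction of \cite{Knauf}. Let $(q,p)$ be the relative position and momentum of one pair, and $y$ the other variables. Near a collision of this pair alone,
\[
F=\frac{|p|^2}{2\mu}-\frac{\gamma}{|q|}+R(q,y),\qquad R\text{ smooth}.
\]
To a state near collision we attach its energy $E$, the time $\tau$ elapsed since the nearby pericentre $q\cdot p=0$, and the values $\hat e,J,y_0$ of $q/|q|$, $q\times p$, $y$ at that pericentre. Thus $(\hat e,J)\in T^*S^2$.

\begin{lem}\label{chart}
The functions $(E,\tau,\hat e,J,y_0)$ extend to collision orbits and are smooth coordinates near collision, with $(\tau,J)\neq0$. They depend smoothly on parameters in $R$. In these coordinates
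\[
F=E,\qquad\varpi=dE\wedge d\tau+\varpi_{T^*S^2}+\varpi_{y_0},
\]
and $q,y$ extend continuously to $(\tau,J)=0$.
\end{lem}

\begin{proof}
Use the classical variables $x=p/|p|^2$ and $x'=|p|^2q-2(q\cdot p)p$. They satisfy
\[
x'\cdot dx=q\cdot dp,\qquad q=|x|^2x'-2(x\cdot x')x,\qquad |q|=|x|^2|x'|.
\]
The function $|q|(F-E)=|x'|/2\mu-\gamma+|x|^2|x'|(R-E)$ is smooth near $\{x=0,\ x'\ne0\}$. On its zero level its vector field is $|q|X_F$. At $x=0$ this field is transverse to the pericentre section $x\cdot x'=0$.

On the section, $r=|q|$ is the small root of $|J|^2/2\mu-\gamma r+r^2(R-E)=0$. Hence $r/|J|^2$ is a smooth positive function of $(E,\hat e,J,y_0)$. The formulas $x=rJ\times\hat e/|J|^2$ and $x'=|J|^2\hat e/r$ then show that $(E,\hat e,J,y_0)$ are smooth coordinates on the section.

Take a flow box based on the section. The time $\tau$ is the integral of $|q|$ along the regularized flow. It is strictly increasing, with nonzero derivative except at collision. This gives the coordinates and the continuity of $q,y$. On the section, $p\cdot dq=(J\times\hat e)\cdot d\hat e$ is the Liouville form of $T^*S^2$. The formula for $\varpi$ follows from $X_F=\partial_\tau$.
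\end{proof}

For each pair $U_j\in\mathcal B$ we adjoin the set $\Col_j=\{\tau=0,\ J=0\}$, of codimension $3$. The result is the \emph{extended phase space}. It is a smooth symplectic manifold on which $F$, $C$ and the rotations are smooth and the positions are continuous. It contains no simultaneous collisions, and no collisions of pairs outside $\mathcal B$.

For a pure Kepler problem we obtain canonical coordinates $(\Lambda,l,\hat e,J)$ near the rectilinear ellipses. Here $\Lambda$ is the Delaunay action and $l$ is the mean anomaly, which we count from the \emph{apocentre}. Collision is $\{l=\pi,\ J=0\}$. We put $j=J/\Lambda$. The eccentricity vector is $e=\sqrt{1-|j|^2}\,\hat e$.

\subsection{Dependence on the perturbation}
The smooth structure just defined depends on the Hamiltonian. The next lemma brings nearby systems to a common manifold.

Let $F_\sigma=F_0+\sigma V$, where $V$ is a smooth rotation-invariant function of the positions. Fix a compact set in the extended phase space of $F_0$. Let $\chi_j$ be a cut-off function of the size of the pair $U_j$, equal to $1$ near $0$. We take the supports so small that they are disjoint near the compact set. On the support of $\chi_j$, let $S_j$ be the integral of $V$ along the orbit from the pericentre of $U_j$ to the current state.

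\begin{lem}\label{triv}
For small $\sigma$ there are symplectic embeddings $\Phi_\sigma$ of a neighbourhood of the compact set into the extended phase space of $F_\sigma$. They preserve $C$ and the collision sets, $\Phi_0$ is the identity, and $F_\sigma\circ\Phi_\sigma$ is jointly smooth, with
\[
F_\sigma\circ\Phi_\sigma=F_0+\sigma\tilde V+O(\sigma^2),\qquad
\tilde V=V-X_{F_0}\sum_j\chi_jS_j\big|_{\sigma=0}.
\]
Positions, and all velocities except those of a pair at its collision, are jointly continuous in $\sigma$ and the point. The construction is smooth in a further parameter $\eta\ge0$, which may multiply the bracket of the outer variables.
\end{lem}

\begin{proof}
Regard $\sigma$ as a coordinate on the union of the phase spaces. There $i_{X_{F_\sigma}}\varpi=-dF_\sigma+V\,d\sigma$. Since $X_{F_\sigma}S_j=V$, the closed form $\tilde\varpi=\varpi-dS_j\wedge d\sigma$ satisfies $i_{X_{F_\sigma}}\tilde\varpi=-dF_\sigma$. It agrees with $\varpi$ on the pericentre section. Therefore
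\[
\tilde\varpi=dE\wedge d\tau+\varpi_{T^*S^2}+\varpi_{y_0}.
\]
Its kernel is spanned by $\partial_\sigma$ in the coordinates of Lemma \ref{chart}, and by $\partial_\sigma+X_{S_j}$ in the original coordinates. So these two vector fields coincide.

Put $S=\sum\chi_jS_j$. The field $\partial_\sigma+X_S$ is then smooth through the collision sets and tangent to them, also at $\eta=0$. Let $\Phi_\sigma$ be its flow. It is symplectic between fibres, and it preserves $C$ because $S$ is rotation-invariant. The derivative of $F_\sigma$ along this field is $V-X_{F_\sigma}S$. The continuity statement follows from Lemma \ref{chart}.
\end{proof}

\begin{rem}\label{drop}
The map $V\mapsto\tilde V$ is linear, and $V$ and $\tilde V$ have the same mean on every quasi-periodic invariant torus of $F_0$.

Suppose that a summand of $V$ does not involve the subsystem containing $U_j$, and that this subsystem is uncoupled in $F_0$. The contribution of this summand to $\chi_jS_j$ is then smooth, and near $\Col_j$ it depends on that subsystem only through $\tau$. Its Hamiltonian flow preserves $C$ and the collision sets. Composing $\Phi_\sigma$ with this flow at time $-\sigma$ removes the contribution from $\tilde V$. We always do so.
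\end{rem}

\subsection{Regular coordinates and the inductive statement}
Let $\cT\subset Y$ be a smooth invariant Lagrangian torus with Diophantine linear flow $\dot\theta=\omega$. The function $|C|$ is constant on $\cT$, so vertical rotations preserve $\cT$. They act on it by translations, since they commute with the flow. By the equivariant Weinstein theorem and Birkhoff normalization, for every $M$ there are canonical coordinates near $\cT=\{I=0\}$ in which
\begin{equation}\label{BNF}
F=h(I)+O(|I|^M),\qquad |C|=\mathrm{const}+v\cdot I,
\end{equation}
with $v$ an integer vector. The quadratic form $T=h''(0)$ is the \emph{torsion} of $\cT$.

Let $\rho(l)$ be the rectilinear Kepler motion, given by $\rho=1+\cos u$ and $l=u+\sin u$, and put $f=\rho^2$. Fix an even integer $Q\ge2$. For a pair $U_j$, let $\mu_j$ be its reduced mass and $a_j$ the semi-major axis for which its mean motion is $\nu_j=Q^{j-1}$. The sets
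\[
Z_j=\{\varphi\in\T:\ \nu_j\varphi=\pi\bmod2\pi\}
\]
are pairwise disjoint, because $\nu_{j'}\varphi=0\bmod 2\pi$ on $Z_j$ for $j'>j$. For the system $A_i$ put
\[
Z=\bigcup Z_j,\qquad d(\varphi)=\sum\mu_ja_j^2f(\nu_j\varphi),
\]
where $U_j$ runs over the pairs of $\mathcal B$ contained in $A_i$.

\begin{defi}
A \emph{$\delta$-torus} of $A_i$ is a torus $\cT$ as above, of negative energy, in the extended phase space of $A_i$, with an angle $\varphi=k\cdot\theta$ ($k$ an integer vector) such that:
\begin{itemize}
\item[(T1)] $k\cdot\omega=1$ and $k\cdot v=0$.
\item[(T2)] $T$ is invertible, $T(k,k)<0$ and $T^{-1}(\omega,\omega)<0$.
\item[(T3)] For each pair $U_j\subset A_i$, $\cT$ meets $\Col_j$ transversally at some point.
\item[(T4)] $\cT$ has no collision where $\operatorname{dist}(\varphi,Z)\ge\delta$. The mean $\tilde d(\varphi)$ of $D_{A_i}$ over the fibres of $\varphi$ satisfies $|\tilde d-d-\mathrm{const}|<\delta$ everywhere, and $|\tilde d''-d''|<\delta$ where $\operatorname{dist}(\varphi,Z)\ge\delta$.
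\item[(T5)] The mean of $D_{A_i}$ on $\cT$ has modulus greater than $(1+|C|)/\delta$.
\end{itemize}
\end{defi}

\begin{prop}\label{induction}
If $Q$ is large enough, then $A_i$ has a $\delta$-torus for every $i\ge2$ and every $\delta>0$.
\end{prop}

The proof occupies Sections \ref{S:nf}--\ref{S:tr}. If $A$ is a cluster, we start from a $\delta'$-torus $\cT_A$ of $A$, with coordinates $(I,\theta,\zeta)$ given by \eqref{BNF} and \eqref{section}. We write $h_A,T_A,\omega,k,v$ for its data.

If $A=U_1$, we let $\cT_A$ be the vertical rectilinear orbit with mean motion $1$. We take $I=\Lambda-\Lambda^0$, $\theta=l$, $k=1$ and $v=0$, where $\Lambda^0$ is the action of this orbit. Then (T1) and (T2) hold, and $\tilde d=d$.

The constants are chosen in this order: the order $M$ of the normal forms, depending only on $N$; the integer $Q$; then, given $\delta$, the number $\delta'$; the amplitude of the libration in Section \ref{S:nf}; and finally $\eta$.

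\section{Normal forms}\label{S:nf}

Let $z$ collect the inner secular variables. For each of $A,B$ that is a pair, these are Darboux coordinates on $T^*S^2$ centred at $(\hat e,J)=(\ez,0)$, in which vertical rotations are linear. For a cluster, the variable is $\zeta$. From now on
\[
y=(I,\ell-\ell_0,\xi,n_1,n_2,z).
\]
We treat the case where $B$ is a pair. If $B$ is a single body, omit the variables $p,s,P,\alpha$ and all terms involving them, and put $h_f=h_A$. A symbol $O(\eta^m)$ denotes $\eta^m$ times a smooth function.

\subsection{The resonant angle}
Let $\nu_B,a_B,\mu_B$ be the constants attached to $B$, let $\Lambda_B^0$ be the corresponding action, and write $F_B=h_B(\Lambda_B)$. Put
\[
s=l_B-\nu_B\varphi,\qquad W(s)=\frac1{2\pi}\int_0^{2\pi}\tilde d(\varphi)f(\nu_B\varphi+s)\,d\varphi .
\]
For small $s$ and $\delta'$, the angle $l_B$ is close to $0$ whenever $\cT_A$ is at a collision. So no simultaneous collision occurs in the region considered.

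\begin{lem}\label{lock}
For small $\delta'$, the function $W$ has a critical point $s_*$ with $W''(s_*)>0$ and $W''''(s_*)<0$. Moreover $s_*\to0$ as $\delta'\to0$.
\end{lem}

\begin{proof}
If $\tilde d=d$, then $W$ is a positive combination of the functions $w_m$ of Lemma \ref{wm}, with $m=\nu_B/\nu_j$ even, and $s_*=0$ works. It is therefore enough to show that $W$ tends to this combination in $C^4$ near $0$, modulo constants, as $\delta'\to0$.

Take a smooth $\psi(\varphi)$ equal to $1$ near $Z_i$ and to $0$ near the collision phases of $A$. On the support of $1-\psi$ the factor $f(\nu_B\varphi+s)$ is smooth, and the uniform bound in (T4) suffices. On the support of $\psi$, (T4) gives convergence of $\tilde d$ in $C^2$. There we integrate by parts twice and use $f''\in L^1$.
\end{proof}

Put $p=\Lambda_B-\Lambda_B^0$ and replace $I$ by $I+\nu_Bkp$. Then $(I,\theta,p,s)$ are canonical. Up to the remainder in \eqref{BNF},
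\[
F_A+F_B=h_A(I-\nu_Bkp)+h_B(\Lambda_B^0+p).
\]
At the origin the first derivative in $p$ vanishes, by (T1). The second derivative is
\[
b=h_B''+\nu_B^2T_A(k,k)<0 .
\]
Let $p_0(I)$ be the critical point in $p$ and $h_f(I)$ the critical value. At $I=0$ we have $h_f'=\omega$ and $h_f''=T_A-\nu_B^2\,T_Ak\otimes T_Ak/b$. Consequently
\begin{equation}\label{hf}
(h_f'')^{-1}=T_A^{-1}+\frac{\nu_B^2}{h_B''}\,k\otimes k,\qquad
h_f''(k,k)=\frac{h_B''}{b}\,T_A(k,k)<0,\qquad (h_f'')^{-1}(\omega,\omega)<0 .
\end{equation}
We replace $p$ by $p-p_0(I)$ and $\theta$ by $\theta+(s-s_*)\nabla p_0(I)$. This change is canonical.

\subsection{The averaged perturbation}
Apply Lemma \ref{triv} and Remark \ref{drop} to \eqref{V}, with $F_0=F_A+F_B+F_{Kep}$ and $\sigma=\eta^6$. The Hamiltonian becomes the smooth function
\begin{equation}\label{smoothF}
F_A+F_B+\eta^2h_K(\ell)+\eta^6(\tilde V_A+\tilde V_B)+\eta^{10}\tilde V_{AB}+O(\eta^{12}).
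\end{equation}
Here $\tilde V_U$ depends only on $U$ and the outer variables. Its mean over $\theta$ at fixed $s$ is therefore independent of $s$.

The outer variables move with speed $O(\eta^3)$. Hence
\[
\tilde V_U=-M_{U'}\tilde D_U(\tilde X)/|\tilde X|^5+O(\eta^2),
\]
where $\tilde D_U(\cdot)$ is a traceless quadratic form depending smoothly and equivariantly on the state of $U$. It differs from $D_U(\cdot)$ by a time derivative along the flow of $F_U$.

For a pair with reduced mass $\mu$ and semi-major axis $a$, the mean of $q\otimes q$ is $\frac{a^2}2\bigl((1-|e|^2)\mathrm{Id}+5e\otimes e-j\otimes j\bigr)$. So the mean of $\tilde D_U(x)$, for $|x|=1$, is $\frac52\mu a^2K_U(x)$, where
\begin{equation}\label{Kpair}
K_U(x)=\tfrac1{10}\bigl(1-6|e|^2+15(e\cdot x)^2-3(j\cdot x)^2\bigr).
\end{equation}
For a cluster, the translations of $\theta$ include the rotations about its own angular momentum $C_A=|C_A|c$. So the mean of $\tilde D_A(x)$ is a smooth function of the actions times
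\begin{equation}\label{Ktop}
K_A(x)=\tfrac12\bigl(3(c\cdot x)^2-1\bigr).
\end{equation}
On $\cT_A$ this function equals the mean of $D_A$.

The mean of $X\otimes X/|X|^5$ on an ellipse of semi-major axis $a$ is $(L/G)^3(\mathrm{Id}-n\otimes n)/2a^3$. Thus at $p=0$ the mean of $\tilde V_A+\tilde V_B$ over $(\theta,\lambda)$ is $F_{quad}+O(\eta^2)$, with
\begin{equation}\label{Fquad}
F_{quad}=\bigl(1-|\xi|^2/\ell\bigr)^{-3}\bigl(\kappa_AK_A(n)+\kappa_BK_B(n)\bigr).
\end{equation}
The $\kappa_U$ are smooth in $(I,\ell)$. At $(0,\ell_0)$, $\kappa_U$ is $M_{U'}/2$ times the mean of $D_U$ on the unperturbed torus. For a single body, $\kappa_B=0$.

Finally, by \eqref{VAB} and Remark \ref{drop}, the mean of $\tilde V_{AB}$ over $(\theta,\lambda)$ at $(y,p,\eta)=0$ is $-\frac94\mu_Ba_B^2W(s)$.

\subsection{Elimination of the fast angles and of the libration}
Call a smooth function \emph{negligible} if it vanishes to order $M$ at $(y,p,\eta)=0$. Put $p=\eta^5p'$ and consider the pendulum
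\[
g_0=\tfrac12bp'^2-\tfrac94\mu_Ba_B^2W(s).
\]
By Lemma \ref{lock} it has a nondegenerate maximum at $(0,s_*)$. Its first Birkhoff coefficient is a nonzero multiple of $3W''W''''-5(W''')^2<0$. Hence arbitrarily close to $(0,s_*)$ there is an annulus with action-angle variables $(P',\alpha)$ on which $g_0'(P')\neq0$ and $g_0''(P')\ne0$. We fix such an annulus. The action conjugate to $\alpha$ for $\varpi$ is $P=\eta^5P'$.

\begin{lem}\label{avg}
A symplectic map $\Psi_1\circ\Psi_2\circ\Psi_3$, preserving $C$, brings \eqref{smoothF} to
\begin{equation}\label{averaged}
h_f(I)+\eta^2h_K(\ell)+\eta^6\bigl(F_{quad}+O(\eta^2)\bigr)+\eta^{10}g(P',y;\eta)
\end{equation}
plus a negligible function. The third term depends only on $(y,\eta)$, and $g(P',0;0)=g_0(P')$. The map is smooth in $(y,\theta,\lambda,P',\alpha,\eta)$ and is the identity at $(y,\eta)=0$.
\end{lem}

\begin{proof}
We use three finite sequences of Lie transforms. The torus actions involved commute with rotations, so all generating functions commute with $C$.

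\emph{Elimination of $\theta$.} This is done before scaling $p$. The unperturbed vector field is $\omega\cdot\partial_\theta$ plus terms vanishing at $(I,p,\eta)=0$. As $\omega$ is Diophantine, a finite Neumann series inverts it on functions of zero $\theta$-mean, modulo negligible functions. We obtain $\Psi_1=\mathrm{id}+O(\eta^6)$, which replaces the perturbation by its $\theta$-mean plus a $\theta$-independent $O(\eta^{12})$. After scaling $p$, the Hamiltonian is
\[
h_f(I)+\eta^2h_K(\ell)+\eta^6f_1(y,\lambda;\eta)+\eta^{10}g_1(y,\lambda,p',s;\eta).
\]
Here $f_1$ is the $\theta$-mean of $\tilde V_A+\tilde V_B$ at $p=0$. The $\lambda$-mean of $g_1$ at $(y,\eta)=0$ is $g_0$.

\emph{Elimination of $\lambda$.} Let $\mathcal F^m$ be the space of functions of the form
\[
\eta^m\tilde f(y,\lambda;\eta)+\eta^{m+5}\tilde g(y,\lambda,p',s;\eta).
\]
The bracket in $(p',s)$ carries the factor $\eta^{-5}$, so $\{\mathcal F^m,\mathcal F^{m'}\}\subset\mathcal F^{m+m'}$. The perturbation lies in $\mathcal F^5$, and $\lambda$ has frequency $\eta^3h_K'(\ell)$. Each averaging step therefore gains two orders. The resulting map $\Psi_2$ has a generating function $\eta^3\tilde f+\eta^7\tilde g$. It replaces $f_1$ and $g_1$ by their $\lambda$-means, up to $O(\eta^3)$ and $O(\eta^2)$ respectively.

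\emph{Elimination of $\alpha$.} Let $\eta^{10}R$ be a term of zero $\alpha$-mean, with $R$ of order $m\ge1$ in $(y,\eta)$. It is removed by a generating function $\pm\eta^5\int R\,d\alpha/g_0'$. The new terms are $\eta^{10}$ times functions of order $m+1$. For the bracket with the term of order $\eta^6$, this uses that its $z$-derivative vanishes at $y=0$, by rotation invariance. Finitely many steps give $\Psi_3$.
\end{proof}

Note that $\Psi_2$ commutes with translations of $\theta$, and $\Psi_3$ with translations of $\theta$ and $\lambda$. They move $(y,\theta,\lambda)$ by $O(\eta^3)$ and $O(\eta^5)$ respectively.

\section{Dynamics of the secular system}\label{S:sec}

In \eqref{averaged} the actions $(I,\ell,P')$ are parameters. All transformations in this section preserve them. They also commute with vertical rotations and with translations of $(\theta,\lambda,\alpha)$.

\subsection{Reduction to the vertical section}
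Let $J^{in}$ be the sum of the angular momenta of $A$ and $B$. On the vertical section of $A_i$,
\begin{equation}\label{tilt}
n_1+in_2=-(J^{in}_1+iJ^{in}_2)/G=O(\eta|z|).
\end{equation}
Apply \eqref{section} to the outer orbit. It shows that the symplectic form of the section is the product form in the remaining variables, plus the differential of
\[
-\frac{J^{in}_1dJ^{in}_2-J^{in}_2dJ^{in}_1}{G(1+n_3)}=O(\eta).
\]
This one-form is invariant under the above symmetries, vanishes at $z=0$, and annihilates $\partial_\theta,\partial_\lambda,\partial_\alpha$. Moser's path method removes it by a map $\mathrm{id}+O(\eta)$ fixing $\{z=0\}$. In the resulting Darboux coordinates, $F_{quad}$ equals \eqref{Fquad} with $n=\ez$, plus $O(\eta)$. By rotation invariance the Hamiltonian \eqref{averaged} is even in $(z,\xi)$.

\subsection{The quadrupolar frequencies}
For a pair, the secular equations of a Hamiltonian $H(e,j)$ are
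\[
\Lambda\,\frac{dj}{dt}=\nabla_jH\times j+\nabla_eH\times e,\qquad
\Lambda\,\frac{de}{dt}=\nabla_eH\times j+\nabla_jH\times e .
\]
For a cluster they are $\dot C_A=\nabla_{C_A}H\times C_A$. Linearize the flow of $F_{quad}$ at $(z,\xi)=0$, and let $e,j,c,n$ stand for horizontal components. We find
\[
\frac{de}{dt}=\frac{9i\kappa_U}{5\Lambda}\,j,\quad
\frac{dj}{dt}=\frac{3i\kappa_U}{\Lambda}(e-n),\quad
\frac{dc}{dt}=\frac{3i\kappa_A}{|C_A|}(c-n),\quad
\frac{d\xi}{dt}=-\frac{3i(\kappa_A+\kappa_B)}{L}\,\xi,
\]
with $n$ given by \eqref{tilt}. Put $\Omega_U=\sqrt{27/5}\,\kappa_U/\Lambda_U$ for a pair, and $\Omega_A=3\kappa_A/|C_A|$ for a cluster.

When $B$ is a pair, the ratios
\begin{equation}\label{ratios}
|\Omega_A/\Omega_B|\quad\text{and}\quad|\kappa_A/\kappa_B|
\end{equation}
are as large as we wish. For $i=2$ they equal $Q$ and $Q^{4/3}$ times constants depending on the masses. For $i>2$ they exceed $\mathrm{const}/\delta'$, by (T5).

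In particular, the eigenvalues of this complex linear system are simple at $\eta=0$. A pair has two modes $Z_{U\pm}$, normalized so that at $\eta=0$
\begin{equation}\label{modes}
j=Z_++Z_-,\qquad e=\sqrt{3/5}\,(Z_+-Z_-).
\end{equation}
First-order perturbation of the eigenvalues gives the rotation rates
\begin{equation}\label{rates}
Z_{U\pm}:\ \pm\Omega_U+\frac{3\eta\kappa_U}{2\ell}+O(\eta^2),\qquad
\zeta:\ \Omega_A+O(\eta),\qquad
\xi:\ -\frac{3\eta(\kappa_A+\kappa_B)}{\ell}.
\end{equation}

Consider a rotation-invariant monomial of degree at most $M'$ in these variables and their conjugates. The \emph{weight} of a variable is its exponent minus that of its conjugate. The weights have sum zero. If the ratios \eqref{ratios} are large in terms of $M'$, we have two non-resonance properties.
\begin{itemize}
\item[(R1)] The rate of the monomial vanishes at $\eta=0$ only if $\zeta$ has weight $0$ and, for each pair $U$, the modes $Z_{U+}$ and $Z_{U-}$ have the same weight $r_U$.
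\item[(R2)] In that case $\xi$ has weight $-2\sum r_U$, and the rate is
\[
\frac{3\eta}{\ell}\sum_{U\text{ a pair}}r_U(\kappa_U+2\kappa_A+2\kappa_B)+O(\eta^2).
\]
The sum vanishes only if all $r_U$ vanish, that is, if the monomial is a function of the actions.
\end{itemize}
For the last assertion, note that the sum is an integer combination of $\kappa_A,\kappa_B$ with bounded coefficients. With two pairs these are $3r_A+2r_B$ and $2r_A+3r_B$. The other cases follow by setting $r_A=0$, or $r_B=\kappa_B=0$.

\subsection{The integrable approximation}
For a pair, let $I_\pm$ be the actions of its two modes. Put
\[
u=\sqrt{3/5}\,(I_++I_-)/\Lambda,\qquad w=J_3/\Lambda=\pm(I_+-I_-)/\Lambda .
\]
For a cluster put $u=|\zeta|^2/|C_A|$. By Appendix \ref{A:torsion} and \eqref{Ktop}, an equivariant symplectic change of $z$, independent of $\eta$, brings $K_U(\ez)$ to $\bar K_U+O(|z|^8)$, where
\begin{equation}\label{Kbar}
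\bar K_U=1-3u+2u^2+\tfrac1{12}u^3-\tfrac1{20}uw^2\quad\text{(pair)},\qquad
\bar K_A=1-3u+\tfrac32u^2\quad\text{(cluster)}.
\end{equation}
Let $\bar F_{quad}$ be \eqref{Fquad} with $\bar K_U$ in place of $K_U(n)$.

There is no $w^2$ term in \eqref{Kbar}, so the torsion in $w$ comes from $uw^2$. We choose the amplitudes large enough for this term to dominate the quartic corrections of order $\eta$, and small enough not to disturb (R2):
\[
\eta=\eps^3,\qquad(z,\xi)=\eps(z',\xi').
\]
The \emph{scaled secular actions} are the actions of the modes of $(z',\xi')$.

\begin{lem}\label{nf}
A further symplectic transformation, which moves $(z',\xi')$ by $O(\eps^2)$, brings \eqref{averaged} to $h+O(\eps^M)$, where
\begin{equation}\label{h}
h=h_f(I)+\eta^2h_K(\ell)+\eta^6\bigl(\bar F_{quad}+\eta\mathcal L+O(\eps^7)\bigr)+\eta^{10}g_2
\end{equation}
depends only on the actions. Here $\mathcal L$ is affine in the $u_U$, $w_U$ and $|\xi|^2$, with coefficients smooth in $(I,\ell,\eps)$. The term $O(\eps^7)$ is smooth in $(I,\ell,\eps)$ and the scaled secular actions. The function $g_2$ is smooth in these and $P'$, and equals $g_0(P')$ at $(I,\ell,\eps)=(0,\ell_0,0)$.
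\end{lem}

\begin{proof}
Up to a function of the parameters, the Hamiltonian and the bracket are
\[
\eta^6\eps^2\bigl[N_0+\eps^2N_2+\eps^3R_3+\eps^4N_4+O(\eps^5)\bigr],\qquad
\eps^{-2}\bigl(\{\,,\}_{z'}+\eps^3\{\,,\}_{\xi'}\bigr).
\]
Here $N_{2m}$ is the part of $\bar F_{quad}$ of degree $m+1$ in the secular actions, and $R_3$ is a quadratic form in $(z',\xi')$. We drop the two prefactors. The Taylor coefficients in $\eps$ are polynomials. The degrees which occur up to order $M$, here and in the steps below, are bounded by a number $M'$ depending only on $M$.

First average over the flows of $u_A$ and $u_B$. The divisors are nonzero by (R1), and the generating function is $O(\eps^3)$. This replaces $R_3$ by its mean, which is linear in the actions by rotation invariance. All other changes are $O(\eps^5)$.

Now $N_0$ and $N_2$ depend on $z'$ only through $u_A,u_B$. So on polynomials commuting with $u_A,u_B$, the bracket with the Hamiltonian has the form $\eps^3(\mathcal D+O(\eps))$. The operator $\mathcal D$ is diagonal on monomials. Since the eigenvalues of the linearized system do not depend on the coordinates, its eigenvalues are $\pm i$ times the coefficients of $\eta$ in (R2). The terms which are not functions of the actions are $O(\eps^5)$. They are therefore removed by generating functions $O(\eps^2)$, with a gain of one order at each step. The normal form changes by $O(\eps^5)$.

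In both stages, the terms of a given order in the result depend only on terms of at most that order in the data. The function $g$ enters the square bracket at order $\eps^{12}$. So the dependence on $P'$ is confined to the last term of \eqref{h}, which has the stated form.
\end{proof}

We restrict to $|I|,|\ell-\ell_0|\le\eps$, with the scaled secular actions in a fixed compact set of positive values. Let $(\bI,\vartheta)$ be the unscaled action-angle variables. Then
\[
F=h(\bI)+R(\bI,\vartheta),\qquad |C|=\mathrm{const}+\hat v\cdot\bI,
\]
and $F$ commutes with $|C|$. The integer vector $\hat v$ has component $-1$ along $\Gamma$.

The transformations of this section shift $\theta$ by $O(\eps^2)$, because their generating functions are $O(\eps^2)$ and smooth in $I$. The shift of $\alpha$ may be large, but it is bounded by a constant times $\eta^{-5}$. Thus, for each $r$, there is an exponent $c=c(N,r)$, \emph{independent of $M$}, such that for small $\eps$
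\begin{equation}\label{poly}
\|h\|_{C^r}\le\eps^{-c},\qquad\|R\|_{C^r}\le\eps^{M-c}
\end{equation}
on action balls of radius $\eps^c$. Likewise, the changes of variables made after \eqref{smoothF}, and their inverses, have $C^2$ norms at most $\eps^{-c}$.

\section{Application of a KAM theorem}\label{S:kam}

\subsection{A KAM theorem with polynomial constants}
We use the classical theorem in the following form.

\begin{theo}\label{KAM}
For $m\ge2$ there is $r$, and for each $c\ge1$ there is $c'$, such that the following holds for small $\varrho>0$. Let $F=h(\bI)+R(\bI,\vartheta)$ be $C^\infty$ on $\{|\bI-\bI^*|<\varrho\}\times\T^m$, with
\[
\|h\|_{C^r}\le\varrho^{-1},\qquad\|h''(\bI^*)^{-1}\|\le\varrho^{-1},\qquad\|R\|_{C^r}\le\varrho^{c'}.
\]
\begin{itemize}
\item[(a)] A set of positive measure is filled by $C^\infty$ invariant Lagrangian tori with Diophantine linear flow, whose linearizing parametrizations are $\varrho^c$-close in $C^1$ to $\vartheta\mapsto(\bI^*,\vartheta)$.
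\item[(b)] If also $|(h'')^{-1}(h',h')|\ge\varrho$ at $\bI^*$, such tori fill a set of positive measure in the level $F=h(\bI^*)$.
\end{itemize}
\end{theo}

We recall how this follows from the KAM theorem with parameters (\cite{Poschel}; see \cite[Theorem B and the estimates of \S3]{Bou}, and \cite{Kou} for explicit constants). That theorem concerns $e(\omega)+\omega\cdot I+\tilde R(I,\vartheta,\omega)$ on $|I|<1$, where a $C^l$ norm of $\tilde R$ is small compared with a power of the Diophantine constant $\gamma$. For each $\gamma$-Diophantine $\omega$ at distance at least $\gamma$ from the boundary, it gives a parameter $\omega'$ and an invariant Lagrangian graph of frequency $\omega$ for that parameter. The shift $\omega'-\omega$, the graph, their Lipschitz constants in $\omega$, and the $C^1$ error of the parametrization are bounded by a positive power of $\|\tilde R\|$ times a negative power of $\gamma$. For large $l$ the tori are differentiable enough for the regularity theorem of \cite{Sal}, so they are $C^\infty$.

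Shrink the ball to a power of $\varrho$ so that $h'$ is a diffeomorphism on it, and let $\gamma$ be a much higher power of $\varrho$. Substitute $\bI=(h')^{-1}(\omega)+\varrho^{c'/2}I$ and divide $F$ by $\varrho^{c'/2}$. Then $\|\tilde R\|\le\varrho^{c'/2-\mathrm{const}}$, and (a) follows for large $c'$.

For (b), the energy of the torus of frequency $\omega$ is $h((h')^{-1}\omega)$, up to an error whose size and Lipschitz constant are a high power of $\varrho$. The derivative of the main term along $\omega\cdot\partial_\omega$ is $(h'')^{-1}(h',h')$. Near a $2\gamma$-Diophantine vector, its ray consists of $\gamma$-Diophantine vectors. So each such ray passing close enough to $h'(\bI^*)$ carries a torus of energy $h(\bI^*)$, with bi-Lipschitz dependence on the ray. This gives (b).

If $\vartheta\mapsto\mathcal U(\vartheta)$ is the angular part of the parametrization, the torsion of the torus is the mean of $D\mathcal U^{-1}F_{\bI\bI}\,D\mathcal U^{-T}$. By taking $c$ large, we can make it agree with $h''(\bI^*)$ up to any given power of $\varrho$.

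\subsection{Torsion}
For each pair we use $I_++I_-$ and $J_3$ as linear coordinates in action space. Let $\Delta$ be the diagonal matrix with the following entries:
\[
\begin{array}{c|cccccc}
\text{action}&I&P&L&I_++I_-\text{ or }|\zeta|^2&J_3&\Gamma\\\hline
\Delta&1&1&\eta^2&\eta^3&\eta^3\eps&\eta^4
\end{array}
\]

\begin{lem}\label{torsion}
Let $I=0$, $\ell=\ell_0$, fix $P'$, and let the scaled secular actions tend to positive limits as $\eps\to0$. Then $\Delta^{-1}h''\Delta^{-1}$ tends to an invertible matrix. Moreover:
\begin{itemize}
\item $h''(k,k)\to h_f''(k,k)<0$;
\item $(h'')^{-1}(h',h')\to(h_f'')^{-1}(\omega,\omega)<0$;
\item $\eta^4(h'')^{-1}(h',\hat v)\to0$, and $\eta^8(h'')^{-1}(\hat v,\hat v)$ has a nonzero limit.
\end{itemize}
\end{lem}

\begin{proof}
Differentiate \eqref{h}. Recall that $\partial_L=\eta\partial_\ell$, $\partial_\Gamma=\eta\partial_{|\xi|^2}$ and $\partial_P=\eta^{-5}\partial_{P'}$. On the term $O(\eps^7)$ and on $g_2$, each derivative in $u$, $w$ or $|\xi|^2$ costs a factor $\eps^{-2}$.

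The $(J_3,J_3)$ entry of a pair is $\eta^6\bigl(-\kappa_Uu/(10\Lambda^2)+O(\eps^3)\bigr)$, and $u/\eps^2$ has a positive limit. The entries coupling $J_3$ to another inner secular action are $O(\eta^6\eps^2)$. The entry coupling it to $\Gamma$ is $O(\eta^7\eps^2)$.

The entries coupling $I$, $L$ and $P$ to an inner secular action are $O(\eta^6)$, $O(\eta^7)$ and $O(\eta^5\eps^{-2})$ respectively. For $\Gamma$ they have one more factor $\eta$. The entries coupling two of $I,L,P$ are $O(\eta^5)$.

It follows that the limit matrix is block diagonal. Its blocks are $h_f''(0)$, $g_0''(P')$, $h_K''(\ell_0)$, a nonzero number for each $J_3$, and one more block. Up to constant rescalings, the last block is the Hessian at the origin of
\[
(1-x)^{-3}\sum_U\kappa_U\bar K_U(u_U,0)
\]
in the variables $u_U$ and $x=|\xi|^2/\ell$. Its $u$-part is diagonal and invertible. By \eqref{Kbar}, the Schur complement of that part is
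\[
\sum_U\kappa_U\Bigl(12-\frac{81}{\partial_u^2\bar K_U(0)}\Bigr).
\]
The factor in parentheses is $-33/4$ for a pair and $-15$ for a cluster. The sum is nonzero because $|\kappa_A|\gg|\kappa_B|$. So the block is invertible, and the $(\Gamma,\Gamma)$ entry of its inverse is nonzero.

Finally $\Delta^{-1}h'\to(\omega,0,\dots,0)$, and $\eta^4\Delta^{-1}\hat v$ tends to minus the unit vector along $\Gamma$. Together with \eqref{hf}, this gives the stated limits.
\end{proof}

By \eqref{poly} and Lemma \ref{torsion}, Theorem \ref{KAM}(a) applies with $\varrho$ a fixed power of $\eps$, once $M$ is large in terms of $N$.

We may also fix $|C|$ and reduce by vertical rotations. This restricts $h$ to a hyperplane $\hat v\cdot\bI=\mathrm{const}$. The inverse of the restricted Hessian is the form
\[
x\longmapsto(h'')^{-1}(x,x)-\frac{(h'')^{-1}(x,\hat v)^2}{(h'')^{-1}(\hat v,\hat v)}
\]
on covectors modulo $\hat v$. By Lemma \ref{torsion} it is bounded by a fixed negative power of $\eps$, and its value at $h'$ has a nonzero limit. Hence Theorem \ref{KAM}(b) applies to the reduced system.

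\section{Transversality}\label{S:tr}

\subsection{Crossing the collision sets}

\begin{lem}\label{cross}
For small $\eps$ there is an action $\bI^*(\eps)$ as in Lemma \ref{torsion}, continuous in $\eps$, with the following property. Every torus which is $\eps^{c_1}$-close in $C^1$ to $\{\bI=\bI^*\}$ meets $\Col_j$ transversally at some point, for each pair $U_j\subset A_i$. The exponent $c_1$ depends only on $N$.
\end{lem}

\begin{proof}
Fix $I=0$, $\ell=\ell_0$ and $P'$. The transformations of Section \ref{S:sec} act on $(\theta,\lambda,\alpha)$ by shifts independent of these angles. We may therefore parametrize a torus $\{\bI=\mathrm{const}\}$ by the angles $(\theta,\lambda,\alpha)$ of Lemma \ref{avg} and the final secular phases. By Lemma \ref{triv}, the collision sets in the variables of \eqref{smoothF} are those of the uncoupled system.

Let $A$ be a cluster, and fix all angles except $\theta$. As $\eps\to0$, the $A$-component of the parametrization tends in $C^1$ to that of $\cT_A$, composed with a translation. So the transverse intersections given by (T3) persist.

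Now let $U\in\{A,B\}$ be a pair. Since $J\perp\hat e$, its collision set is given by $l_U=\pi$ and $j=0$, where $j$ denotes the horizontal component. In the final scaled modes, \eqref{modes} gives
\[
j=\eps\bigl(Z'_++Z'_-+O(\eps)\bigr),\qquad e=\eps\sqrt{3/5}\,\bigl(Z'_+-Z'_-+O(\eps)\bigr).
\]
Fix $Z'_-=-1$, the angles $\lambda,\alpha$, and nonzero values of $\xi'$ and, if present, $\zeta'$. At $\eps=0$ the equations $l_U=\pi$, $j/\eps=0$ have a solution with $Z'_+=1$. The implicit function theorem continues it to small $\eps$. The unknowns are $Z'_+$ and a displacement of $\theta$ along $\omega$. If both $A$ and $B$ are pairs, we solve the two systems together, with a separate $\theta$ for each; at $\eps=0$ they are uncoupled. The solution defines $\bI^*(\eps)$.

We compute the Jacobian of $(l_U,j)$ at this point in three directions tangent to the torus. Along $\omega\cdot\partial_\theta$, the derivatives are $\nu_U+o(1)$ and $O(\eta^6)$, since only $\Psi_1$ makes $j$ depend on $\theta$. Along the phase of $Z'_+$, the derivative of $j$ is $i\eps+O(\eps^2)$.

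Along $\lambda$, the main contribution comes from $\Psi_2$. By its cohomological equation, $\eta^3h_K'\partial_\lambda j$ is, to leading order, the oscillating part of the rate of change of $j$ under $\eta^6f_1$. The part of $f_1$ involving $U$ is
\[
-2\kappa_UK_U(\tilde X/|\tilde X|)/|\tilde X|^3+O(\eta^2),
\]
and $\tilde X=e^{i\lambda}+O(\eps)$ has vertical component $O(\eta\eps)$. By \eqref{Kpair}, this rate is
\[
\frac{3i\eta^6\kappa_U}{\Lambda}\bigl(e+\bar e\exp(2i\lambda)+O(\eps^2)\bigr).
\]
The higher Lie terms of $\Psi_2$, and the map $\Psi_1$, contribute $O(\eta^6)$ to $\partial_\lambda j$. As $e=2\sqrt{3/5}\,\eps+O(\eps^2)$, we get
\[
\partial_\lambda j=\eta^3\eps\bigl(i\beta\exp(2i\lambda)+O(\eps)\bigr),\qquad\beta\in\R\setminus\{0\}.
\]
Choose $\lambda=\pi/4$. The derivatives of $l_U$ in the last two directions are bounded. So the Jacobian determinant is $\eta^3\eps^2$ times a quantity with a nonzero limit.

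In all cases the Jacobian has an inverse bounded by a fixed power of $\eps^{-1}$. The changes of variables have $C^2$ norms bounded in the same way. The inverse function theorem now gives the exponent $c_1$.
\end{proof}

\subsection{End of the induction}
\begin{proof}[Proof of Proposition \ref{induction}]
Apply Theorem \ref{KAM}(a) at $\bI^*(\eps)$. Take $c$ so large that Lemma \ref{cross} applies to the resulting tori and that their torsions and frequencies satisfy the conclusions of Lemma \ref{torsion}. This, with the same requirement for the reduced system, fixes $M$ in terms of $N$. In turn $M$ fixes $M'$ and the lower bound on $Q$.

Let $\cT$ be one of these tori. Let $\theta$ now denote the block of its linearizing angles corresponding to $I$, and put $\varphi=k\cdot\theta$. Vertical rotations translate $\theta$ along $v$, so they preserve $\varphi$. We have $\dot\varphi=1+o(1)$. A scaling with factor $1+o(1)$ gives (T1), and does not affect the estimates below. The energy tends to $h_f(0)<0$. Lemmas \ref{torsion} and \ref{cross} give (T2) and (T3).

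For (T4) and (T5), write
\[
D_{A_i}=D_A+D_B+D_X,\qquad D_X=\frac{M_AM_B}{2(M_A+M_B)}\bigl(3X_3^2-|X|^2\bigr).
\]
On $\cT$ the vectors $X,\dot X,\ddot X$ are bounded by constants times $\eta^{-2},\eta,\eta^4$. So $|\ddot D_X|\le\mathrm{const}\,\eta^2$. Taking means over the fibres of $\varphi$ turns time derivatives into $\varphi$-derivatives. The fibre mean of $D_X$ is periodic, so it differs from a constant by at most $\mathrm{const}\,\eta^2$ in $C^2$.

On the other hand, $D_X$ is asymptotic to a negative constant times $\eta^{-4}$, while $D_A,D_B$ are bounded and $|C|$ is of order $\eta^{-1}$. This gives (T5).

Up to errors which tend uniformly to zero with $\eps$, the point of $\cT$ with angle $\theta$ has the following components.
\begin{itemize}
\item Its $A$-component is the point of $\cT_A$ with angle $\theta-(s-s_*)\nabla p_0(0)$.
\item If $B$ is a pair, its $B$-component is the point of the vertical rectilinear orbit with $l_B=\nu_B\varphi+s-\nu_B(s-s_*)\,k\cdot\nabla p_0(0)$.
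\end{itemize}
The functions $D_A,D_B$ are continuous. Away from collisions, $\ddot D_A$ and $\ddot D_B$ are continuous functions of positions and velocities, to which the coupling contributes $O(\eta^6)$. Choose first $\delta'\ll\delta$, which makes $s_*$ small. Then choose the annulus so that $s-s_*$ is small, and finally choose $\eps$. With the continuity statement of Lemma \ref{triv}, property (T4) for $\cT$ follows from (T4) for $\cT_A$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
Carry out the construction for the last unit, keeping every choice fixed except $\eps$. Let $E(\eps)=h(\bI^*(\eps))$, and let $C(\eps)$ be the vertical angular momentum at $\bI^*(\eps)$. Both are continuous. As $\eps\to0$, $E(\eps)$ has a negative limit and $|C(\eps)|\to\infty$. So $|E(\eps)||C(\eps)|^2$ takes every sufficiently large value. By scaling and rotation, it suffices to treat the levels $(E(\eps),C(\eps))$.

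Apply Theorem \ref{KAM}(b) to the system reduced at $C(\eps)$. We obtain Diophantine tori of dimension $3N-5$. Their preimages are invariant tori of dimension $3N-4$ which fill a set of positive measure in the level. The flow on each preimage is conjugate to a linear flow: the derivative of the remaining angle is a smooth function on a Diophantine torus, hence cohomologous to a constant.

By Lemma \ref{cross}, each of these tori meets every $\Col_j$. The mutual distances are continuous functions on the reduced torus, in which every half-orbit is dense. For a pair of $\mathcal B$ the distance vanishes somewhere but not identically, which gives (2). Any other distance does not vanish on the extended phase space, so it is bounded below on the torus. This gives (3).

It remains to discard the collision orbits. On $\Col_j$ the energy is one of the coordinates of Lemma \ref{chart}, and $C$ is the angular momentum of the variables $y_0$. These include the outer orbit, whose angular momentum is nonzero. So $(F,C)$ restricted to $\Col_j$ is a submersion near our tori, and $\Col_j$ has codimension $3$ in the level. The orbits through it lie in a smooth image of a manifold whose dimension is two less than that of the level. They form a null set, and all the remaining orbits satisfy (1).

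In the same way, Theorem \ref{KAM}(a) gives a set of positive measure of orbits satisfying (1)--(3) in $Y\cap\{F<0\}$. Its saturation by rotations has positive measure in the phase space. Its further saturation by scalings meets some negative energy surface in a set of positive measure, by Fubini's theorem. By scale invariance it meets every negative energy surface in such a set.
\end{proof}

\appendix

\section{The resonant potential}

\begin{lem}\label{wm}
For even $m\ge2$, the function
\[
w_m(s)=\frac1{2\pi}\int_0^{2\pi}f(\varphi)f(m\varphi+s)\,d\varphi
\]
is even and smooth for $|s|<\pi$. It satisfies $w_m''(0)>0$ and $w_m''''(0)<0$.
\end{lem}

\begin{proof}
The function $f$ is even, $C^1$, and smooth except at $\pi$. From $\rho''=-\rho^{-2}$ and $\rho'^2=2/\rho-1$ we get
\[
f''=\frac2\rho-2\in L^1,\qquad\Bigl(\frac1\rho\Bigr)''=\frac{2\rho'^2}{\rho^3}+\frac1{\rho^4}>0 .
\]
So $f''$ is strictly convex between its singularities. On $(0,\pi)$ we have $f'<0$, and $f''$ is strictly increasing.

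Put $g(x)=\frac1m\sum_{r=0}^{m-1}f\bigl((x+2\pi r)/m\bigr)$. Then $w_m(s)$ is the mean of $g(x)f(x+s)$. The function $g$ is even, $2\pi$-periodic and $C^1$. Because $m$ is even, it is singular only at $x=0$. The singularities of the two factors are thus disjoint for $|s|<\pi$. Hence $w_m$ is smooth there, and derivatives can be moved from one factor to the other.

On $(0,2\pi)$ the function $g''$ is strictly convex and symmetric about $\pi$. So it is strictly decreasing on $(0,\pi)$. As $g'(0)=g'(\pi)=0$, it follows that $g'>0$ on $(0,\pi)$. Therefore
\[
w_m''(0)=-\frac1\pi\int_0^\pi g'f'>0,\qquad w_m''''(0)=\frac1\pi\int_0^\pi g''f''<0 .
\]
The last inequality is Chebyshev's: on $(0,\pi)$ the functions $g''$ and $f''$ have mean zero and are strictly monotone in opposite senses.
\end{proof}

\section{Torsion at the perpendicular rectilinear orbit}\label{A:torsion}

We prove \eqref{Kbar} for a pair. By scaling $J$ we may take $\Lambda=1$. Let $\phi$ be the colatitude of $\hat e$, $p_\phi$ its conjugate momentum, $x=\sin^2\phi$ and $w=J_3$. Then $|j|^2=p_\phi^2+w^2/x$, and \eqref{Kpair} gives
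\[
\mathcal E:=10\bigl(1-K_U(\ez)\bigr)=9|j|^2+15(1-|j|^2)x+3w^2 .
\]
The quadratic part is an isotropic oscillator. A polynomial commuting with it and with $w$ is a function of $I_+,I_-$. So an equivariant Birkhoff normal form exists to every order and depends only on the actions. We compute it from $I_++I_-=2I_r+|w|$, where $I_r=\frac1{2\pi}\oint p_\phi\,d\phi$.

Solving for the momentum,
\[
p_\phi^2=\frac{15(x_+-x)(x-x_-)}{x(9-15x)},\qquad
m:=\frac{x_++x_-}2=\frac{\mathcal E+12w^2}{30},\qquad x_+x_-=\frac35w^2 .
\]
Hence
\[
\sqrt{\tfrac35}\;2I_r=\frac1\pi\int_{x_-}^{x_+}\frac{\sqrt{(x_+-x)(x-x_-)}}{x\sqrt{(1-x)(1-5x/3)}}\,dx .
\]
We have $\bigl((1-x)(1-5x/3)\bigr)^{-1/2}=1+\frac43x+\frac{11}6x^2+O(x^3)$. The integrals of $\frac1\pi\sqrt{(x_+-x)(x-x_-)}$ against $x^{-1}$, $1$ and $x$ are
\[
m-\sqrt{x_+x_-},\qquad\tfrac12(m^2-x_+x_-),\qquad\tfrac m2(m^2-x_+x_-).
\]
Writing $O_4$ for terms of order four in the actions, we obtain
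\[
u=\sqrt{\tfrac35}\,(2I_r+|w|)=m+\Bigl(m^2-\frac35w^2\Bigr)\Bigl(\frac23+\frac{11}{12}m\Bigr)+O_4 .
\]
Inverting,
\[
m=u-\frac23u^2+\frac25w^2-\frac1{36}u^3+\frac1{60}uw^2+O_4 .
\]
Therefore
\[
K_U(\ez)=1-3m+\frac65w^2=1-3u+2u^2+\frac1{12}u^3-\frac1{20}uw^2+O_4 .
\]

\begin{thebibliography}{99}

\bibitem{Marchal} C.~Marchal, Collisions of stars by oscillating orbits of the second kind, \emph{Acta Astronautica} 5 (1978), 745--764.

\bibitem{CL} A.~Chenciner and J.~Llibre, A note on the existence of invariant punctured tori in the planar circular restricted three-body problem, \emph{Ergodic Theory Dynam. Systems} 8 (1988), 63--72.

\bibitem{F02} J.~F\'ejoz, Quasiperiodic motions in the planar three-body problem, \emph{J. Differential Equations} 183 (2002), 303--341.

\bibitem{Zhao} L.~Zhao, Quasi-periodic almost-collision orbits in the spatial three-body problem, \emph{Comm. Pure Appl. Math.} 68 (2015), 2144--2176; arXiv:1308.2484.

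\bibitem{GKZ} M.~Guardia, V.~Kaloshin and J.~Zhang, Asymptotic density of collision orbits in the restricted circular planar 3 body problem, arXiv:1805.00800.

\bibitem{Pasiut} A.~Pasiut, Oscillatory motion to collision and infinity in the Earth--Moon restricted three body problem, arXiv:2608.05400.

\bibitem{F04} J.~F\'ejoz, D\'emonstration du ``th\'eor\`eme d'Arnold'' sur la stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman), \emph{Ergodic Theory Dynam. Systems} 24 (2004), 1521--1582.

\bibitem{CP} L.~Chierchia and G.~Pinzari, The planetary $N$-body problem: symplectic foliation, reductions and invariant tori, \emph{Invent. Math.} 186 (2011), 1--77.

\bibitem{BFM} I.~Baldom\'a, E.~Fontich and P.~Mart\'in, Whiskered parabolic tori in the planar $(n+1)$-body problem, arXiv:1812.01286.

\bibitem{MS} R.~Mart\'inez and C.~Sim\'o, The degree of differentiability of the regularization of simultaneous binary collisions in some $N$-body problems, \emph{Nonlinearity} 13 (2000), 2107--2130.

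\bibitem{DD} N.~Duignan and H.~R.~Dullin, On the $C^{8/3}$-regularisation of simultaneous binary collisions in the planar four-body problem, \emph{Nonlinearity} 34 (2021), 4944--4982.

\bibitem{BV} S.~Breiter and D.~Vokrouhlick\'y, \emph{Mon. Not. R. Astron. Soc.} 475 (2018), 5215.

\bibitem{Tremaine} S.~Tremaine, Resonant capture in quadruple stellar systems, arXiv:2003.01141.

\bibitem{LZ} M.~Lidov and S.~Ziglin, Non-restricted double-averaged three body problem in Hill's case, \emph{Celestial Mech.} 13 (1976), 471--489.

\bibitem{MPY} K.~R.~Meyer, J.~F.~Palaci\'an and P.~Yanguas, Invariant tori in the lunar problem, \emph{Publ. Mat.}, extra volume (2014), 353--394.

\bibitem{PSY} J.~F.~Palaci\'an, F.~Sayas and P.~Yanguas, Invariant tori of rectilinear type in the spatial three-body problem, \emph{J. Differential Equations} (2024).

\bibitem{Knauf} A.~Knauf, The $n$-centre problem of celestial mechanics for large energies, \emph{J. Eur. Math. Soc.} 4 (2002), 1--114; and Regularisation by Hamiltonian extension, arXiv:2408.00877.

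\bibitem{Poschel} J.~P\"oschel, Integrability of Hamiltonian systems on Cantor sets, \emph{Comm. Pure Appl. Math.} 35 (1982), 653--696.

\bibitem{Bou} A.~Bounemoura, Positive measure of KAM tori for finitely differentiable Hamiltonians, \emph{J. \'Ec. polytech. Math.} 7 (2020), 1113--1132; numbering as in arXiv:1812.03067.

\bibitem{Kou} C.~E.~Koudjinan, A KAM theorem for finitely differentiable Hamiltonian systems, \emph{J. Differential Equations} 269 (2020), 4720--4750.

\bibitem{Sal} D.~A.~Salamon, The Kolmogorov--Arnold--Moser theorem, \emph{Math. Phys. Electron. J.} 10 (2004), Paper 3.

\end{thebibliography}

\end{document}
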